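\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\rr}{\mathfrak r}
\newcommand{\G}{\mathsf G}
\newcommand{\HH}{\mathsf H}
\newcommand{\dd}{\mathsf d}
\newcommand{\sa}{\mathsf a}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\tru}{\operatorname{tr}_u}
\newcommand{\nm}[1]{[\![#1]\!]}

\begin{document}

\title[Polynomials in complex Ginibre matrices]{Singular values for polynomials in complex Ginibre matrices: universality of the hard edge phase transition}
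\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Forrester and Liu found a hard edge phase transition, with a new critical kernel, in a determinantal model of Ginibre products with a source. We prove that this transition is universal for noncommutative polynomials in independent complex Ginibre matrices. Every irreducible polynomial falls into one of three phases, according to the growth rate of the coefficients of its inverse. Its smallest singular values follow the Bessel kernel on the scale $N^{-1}$, follow the critical kernel on the scale $N^{-3/4}$, or stay away from zero. We also find the limit for products of distinct subcritical and critical factors in the same matrices, under a non-splitting condition. It is given by the Meijer G-kernel if no factor is critical, and by the Forrester--Liu kernel if one factor is critical. The proofs use no determinantal structure. They rest on an exact double integral for the Gram matrix of finitely many solutions of a linear system.
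\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $X=(X_1,\dots,X_d)$ be independent $N\times N$ complex Ginibre matrices, with entries of variance $1/N$. We list singular values as $s_1\le s_2\le\cdots$. When they accumulate at the origin, this point is called a hard edge, and one asks for the joint law of the first few $s_i$ after rescaling.

For a product of $r+1$ independent Ginibre matrices the $s_i^2$ form a determinantal point process \cite{AKW}. Kuijlaars and Zhang \cite{KZ} showed that the points $N^{r+2}s_i^2$ converge to the determinantal process on $(0,\infty)$ with the Meijer G-kernel
\begin{equation}\label{KZ}
K^{{\rm h},r}(x,y)=\int_0^1\phi_r(ux)\psi_r(uy)\,du .
\end{equation}
Here $\phi_r=G^{1,0}_{0,r+2}$ and $\psi_r=G^{r+1,0}_{0,r+2}$, with all parameters zero. The case $r=0$ is the Bessel kernel.

Forrester and Liu \cite{FL} added a source $\sqrt b\,I$ to the rightmost factor and found a transition at $b=1$. For $b=(1-\tau/\sqrt N)^{-1}$ they proved \cite[Theorem 1.2]{FL} that the points $N^{r+3/2}s_i^2$ converge to the determinantal process with the critical kernel
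\begin{equation}\label{FL}
\mathcal K^{{\rm h},r}(x,y;\tau)=\frac1{2\pi i}\int_0^\infty du\int_{i\mathbb R}dv\,
\frac{e^{-\tau u-u^2/2+\tau v+v^2/2}}{u-v}\,\phi_r(ux)\psi_r(vy).
\end{equation}
For $r=0$ this process also governs non-intersecting squared Bessel paths at the moment they reach the wall \cite{KMW}.

Both results depend on a closed form for the joint density. As pointed out in \cite{FL}, this starting point is already lost when two factors carry a source. It is thus natural to ask whether \eqref{KZ} and \eqref{FL} belong to a few solvable products or to a general class of matrix models. We answer this for noncommutative polynomials $p(X)$.

For general polynomials, norms converge to their free limits \cite{HT}. Lower bounds on the least singular value of $p(X)-z$, and with them convergence to the Brown measure, are proved in \cite{CGH} for degree two and in \cite{Han} for all degrees. These are bounds rather than limit laws. For self-adjoint polynomials in Wigner matrices there are local laws \cite{EKN}, and bulk universality was recently proved by Guionnet, Huang and Wang \cite{GHW}. For block matrices with a variance profile, Kr\"uger and Renfrew \cite{KR} showed that the block triangular structure determines the singularity of the density at the origin. Ebke and Kr\"uger \cite{EK} obtained microscopic limits of the one-point function in Gaussian models of that type.

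\subsection{Main results}
Let $\F=\C\langle x_1,\dots,x_d\rangle$ be the algebra of noncommutative polynomials. A nonconstant $p\in\F$ is \emph{irreducible} if it is not a product of two nonconstant polynomials. If $p(0)\ne0$, expand $p^{-1}=\sum_w\alpha_ww$ as a formal series in words and put
\[
\rr(p)=\limsup_{n\to\infty}\Big(\sum_{|w|=n}|\alpha_w|^2\Big)^{1/n}.
\]
If $p(0)=0$, put $\rr(p)=\infty$. We call $p$ \emph{subcritical}, \emph{critical} or \emph{supercritical} according as $\rr(p)>1$, $\rr(p)=1$ or $\rr(p)<1$. For example $\rr(x_1+\sqrt b)=1/b$. For the relation of this threshold to spectra in free probability see \cite{JMS,Mi}. A critical irreducible $p$ has one further invariant $\beta(p)\in(0,1]$, given by \eqref{beta} below.

Convergence of a sequence of points always means joint convergence in distribution of its first $k$ terms, for every $k$.

\begin{theorem}[Phase transition]\label{T1}
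Let $p$ be irreducible. There is a constant $c>0$ with the following property.
\begin{enumerate}
\item[(i)] If $p$ is subcritical, the points $cN^2s_i(p(X))^2$ converge to the determinantal process with kernel $K^{{\rm h},0}$.
\item[(ii)] If $p$ is critical, $z_N\to0$ and $\sqrt{N/\beta(p)}\,(1-\rr(p-z_N))\to\tau$, the points $cN^{3/2}s_i(p(X)-z_N)^2$ converge to the determinantal process with kernel $\mathcal K^{{\rm h},0}(\cdot,\cdot;\tau)$.
\item[(iii)] If $p$ is supercritical, $s_1(p(X))$ converges almost surely to a positive constant.
\end{enumerate}
\end{theorem}

Part (iii) follows quickly from known results and is included to complete the picture. Suppose that a nonconstant $p$ is not of the form $f(q)$ with $q\in\F$ and $f$ a one-variable polynomial of degree at least two. Then $p-z$ is irreducible for all but finitely many $z\in\C$, by the free Bertini theorem \cite{Vo}. Theorem \ref{T1} therefore gives the hard edge of $p(X)-z$ at all those $z$. In particular, no other critical behaviour occurs there, whatever the geometry of the set $\{z:\rr(p-z)=1\}$.

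The kernels with $r\ge1$ come from factorisation. Let $p_0,\dots,p_r$ be irreducible, each subcritical or critical. They may depend on the same variables. We assume:
\begin{enumerate}
\item[(A)] no two of the sets $\{Z:\det p_j(Z)=0\}$ coincide, where $Z$ runs over $d$-tuples of square matrices of all sizes;
\item[(B)] $1\notin p_j\F+\F p_{j-1}$ for $1\le j\le r$.
\end{enumerate}
Condition (B) holds, for instance, if consecutive factors have a common zero in $\C^d$. For subcritical $p_j$ set $z_{j,N}=0$. For critical $p_j$ let $z_{j,N}\to0$ with
\[
\sqrt{N/\beta(p_j)}\,\big(1-\rr(p_j-z_{j,N})\big)\to\tau_j\in\mathbb R .
\]

Let $D_j=\diag(\xi_1^{-1/2},\xi_2^{-1/2},\dots)$, where the $\xi_i$ form the determinantal process with kernel $K^{{\rm h},0}$ or $\mathcal K^{{\rm h},0}(\cdot,\cdot;\tau_j)$, according to the phase of $p_j$. Let $\Gamma_1,\dots,\Gamma_r$ be infinite matrices of independent standard complex Gaussians. All these objects are taken independent.

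\begin{theorem}[Universal hard edge limit]\label{T2}
Assume {\rm(A)} and {\rm(B)}. Let $n_{\rm s}$ of the factors be subcritical and $n_{\rm c}$ critical, and put $\kappa=1+n_{\rm s}+n_{\rm c}/2$. Almost surely
\[
T=D_r\Gamma_rD_{r-1}\cdots\Gamma_1D_0
\]
is a Hilbert--Schmidt operator of infinite rank. There is $c>0$ such that the points
\[
cN^{\kappa}s_i\big((p_0(X)-z_{0,N})\cdots(p_r(X)-z_{r,N})\big)^2
\]
converge to the reciprocals of the nonzero eigenvalues of $T^*T$. The limit is determinantal with kernel $K^{{\rm h},r}$ if $n_{\rm c}=0$, and with kernel $\mathcal K^{{\rm h},r}(\cdot,\cdot;\tau_j)$ if $p_j$ is the only critical factor.
\end{theorem}

The constant $c$ is given in \eqref{c}. As an example, the matrix
\[
X_1(X_1X_2-X_2X_1)(X_1X_2+X_2X_1+\sqrt2)
\]
has $\kappa=7/2$ and limiting kernel $\mathcal K^{{\rm h},2}(\cdot,\cdot;0)$.

We apply the inverse matrix to $m$ Gaussian vectors and find the limit of the Gram matrix of the results. Recovering extreme eigenvalues from such samples is an idea of Olshanski--Vershik \cite{OV} and of Tao--Vu \cite{TV}. The Gram matrix has an exact density, the product of a positive Gaussian factor and a fermionic integral. This division follows Fyodorov's approach \cite{Fy}; for a single shifted Ginibre matrix, supersymmetric formulas were analysed in \cite{CES}. Our main tool is a normal form for the coefficients, in the spirit of operator scaling \cite{Gu}. In this form the real contour passes through the dominant saddles, and the determinants that depend on the polynomial cancel exactly.

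Section \ref{S2} gives the normal forms and the double integral. Section \ref{S3} evaluates its limit and proves both theorems. Section \ref{S4} treats products with a source in every factor, and Section \ref{S5} lists open problems.

\section{Linearization and double integral for the Gram matrix}\label{S2}

We write $\|\cdot\|$ for the Hilbert--Schmidt norm. Lebesgue measures and the volume of $U(m)$ refer to this norm.

\subsection{Stable pencils}
A \emph{pencil} is a matrix $L=A_0+\sum_{i=1}^dA_ix_i$, evaluated as $A_0\otimes I+\sum_iA_i\otimes X_i$. Put
\[
\Phi(V)=\sum_{i\ge1}A_iVA_i^*,\qquad \Phi^*(V)=\sum_{i\ge1}A_i^*VA_i .
\]
A nonconstant $k\times k$ pencil is \emph{stable} if $\dim\sum_{i\ge0}A_iU>\dim U$ for every subspace $0\ne U\ne\C^k$. Let $\rr(L)$ be the spectral radius of $V\mapsto A_0^{-1}\Phi(V)A_0^{-*}$, and $\rr(L)=\infty$ if $A_0$ is singular. The three phases of a pencil are defined from $\rr(L)$.

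We use the following known facts.
\begin{itemize}
\item (Schur's lemma \cite{Ki}.) Let $L,L'$ be stable and $L'K=K'L$ with constant matrices $K,K'$. Then $K,K'$ are both zero or both invertible. In the second case $L$ and $L'$ are called isomorphic. If $L=L'$, then $K=K'$ is a scalar.
\item (\cite[Theorem 5.8.8]{Co}; see \cite[Section 2]{HKV}.) Let $p$ be irreducible, and let $L$ be obtained from $p\oplus I$ by left and right multiplication with matrices invertible over $\F$. If $A_1,\dots,A_d$ have no common kernel and no common left kernel, then $L$ is stable.
\item (\cite[Section 2]{HKV}.) If $L$ is stable, then $\det L(X)\neq0$ almost surely for all large $N$.
\end{itemize}

\begin{lemma}\label{lin}
For irreducible $p$ there are a stable pencil $L$, a constant column $e$ and a constant row $e'$ such that $e'L^{-1}e=p^{-1}$, $\det L(Z)=\pm\det p(Z)$ and $\rr(L)=\rr(p)$. The entries of $L^{-1}ep$ and $pe'L^{-1}$ are polynomials. Replacing $p$ by $p-z$ replaces $L$ by $L-zee'$.
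\end{lemma}

\begin{proof}
Write $q=q(0)+\sum_ix_i\partial_iq$ for $q\in\F$. Let $\mathcal V$ be the span of the iterated derivatives of $p$ of order at least one. It contains $1$. Choose a basis $q_1=1,\dots,q_k$ of $\mathcal V$ adapted to the filtration by degree, and extend $q_j\mapsto y_j$ linearly to a map $q\mapsto y_q$. Let $L$ be the coefficient matrix of the forms
\[
p(0)y_1+\sum_ix_iy_{\partial_ip},\qquad q_j(0)y_1+\sum_ix_iy_{\partial_iq_j}-y_j\quad(2\le j\le k).
\]
Deleting the first row and column leaves a triangular matrix with diagonal entries $-1$, which is invertible over $\F$. The last $k-1$ forms vanish exactly when $y_j=q_jy_1$, so the Schur complement is $p$. With $e=e'^{T}$ the first basis vector, this gives everything except stability and $\rr(L)=\rr(p)$.

The $\partial_ip$ and $\partial_iq_j$ span $\mathcal V$, so $A_1,\dots,A_d$ have no common kernel. The polynomials $p,q_2,\dots,q_k$ are independent modulo constants, so there is no common left kernel. Hence $L$ is stable.

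Finally, $A_0$ is singular exactly when $p(0)=0$. Otherwise multiply $L$ and $e$ by $A_0^{-1}$. Then $\sum_{|w|=n}|\alpha_w|^2=e'\Phi^n(ee^*)e'^*$. By stability the $A_i$ have no common invariant subspace, so $\sum_{n<k}\Phi^n(ee^*)$ and $\sum_{n<k}\Phi^{*n}(e'^*e')$ are positive definite. The growth rate is therefore the spectral radius of $\Phi$.
\end{proof}

\begin{lemma}[Normal forms]\label{nf}
Let $L$ be stable. By left and right multiplication with constant invertible matrices one can arrange that
\begin{equation}\label{fix}
\Phi(u)=\Phi^*(u)=u\quad\text{for some } u>0\text{ with }\Tr u^2=1,
\end{equation}
together with either one of the following.
\begin{enumerate}
\item[(a)] If $\rr(L)>1$: $A_0=(I-v^2)^{1/2}$, where $v=tu$ and $t>0$.
\item[(b)] If $\rr(L)<\infty$: $A_0=aI$, where $a^{-2}=\rr(L)$. This form can be chosen to depend continuously on $L$.
\end{enumerate}
\end{lemma}

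\begin{proof}
(b) First make $A_0=I$. The map $\Phi$ is then irreducible. By the Perron--Frobenius theorem \cite{EH}, $\rr(L)>0$ is a simple eigenvalue of $\Phi$ and $\Phi^*$, with positive definite eigenvectors $V$ and $V'$. A similarity $S$ with $SVS^*=S^{-*}V'S^{-1}$ makes the two eigenvectors equal. Now multiply $L$ by $a$. Each step is continuous in $L$.

(a) We have $\Phi(V)>0$ for $V>0$. Indeed, if $y\ne0$ and $y^*A_i=0$ for all $i\ge1$, then the coefficients map $\ker(y^*A_0)$ into $y^\perp$. This contradicts stability if $k\ge2$, and $L$ is constant if $k=1$. Consider the scale invariant function
\begin{equation}\label{F}
F(V)=\Tr\Phi(V)^{-1}A_0VA_0^*+\log\det\Phi(V)-\log\det V,\qquad V>0 .
\end{equation}
With $\Psi(V)=\Phi(V)+A_0VA_0^*$ we have $F(V)\ge\log(\det\Psi(V)/\det V)$.

Let $\lambda_1\ge\dots\ge\lambda_k$ be the eigenvalues of $V$. For a projection $\Pi$ of rank $j$, $1\le j<k$, stability and compactness bound the $(j+1)$-st eigenvalue of $\Psi(\Pi)$ below by some $c_0>0$. So the $(j+1)$-st eigenvalue of $\Psi(V)$ is at least $c_0\lambda_j$, and $F(V)\ge\log(\lambda_1/\lambda_k)-C$. Thus $F$ attains its minimum.

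After a change of bases the minimum is at $V=I$, and $\Phi(I)=I$. Stationarity reads $\Phi^*(w)=w'$, where $w=I-A_0A_0^*$ and $w'=I-A_0^*A_0$ have the same spectrum. If $w'\le0$, then $A_0^{-1}\Phi(I)A_0^{-*}\le I$ and $\rr(L)\le1$, which is excluded. So the spectral projection $\Pi$ of $w'$ for $(0,\infty)$ is nonzero, and
\[
\Tr w_+=\Tr\Pi w'=\Tr\Phi(\Pi)w,\qquad 0\le\Phi(\Pi)\le I .
\]
This forces $\Phi(I-\Pi)$ to vanish on the range of $w_+$. Hence $A_1,\dots,A_d$ map $\ker\Pi$ into $\ker w_+$. So does $A_0$, because $wA_0=A_0w'$. These two spaces have equal dimension, so $\ker\Pi=0$ by stability. Thus $w>0$.

By unitary changes of bases make $A_0\ge0$, so that $w=w'=v^2$ with $v>0$. Replacing each $A_i$ by $v^{1/2}A_iv^{-1/2}$ fixes $A_0$ and gives $\Phi(v)=\Phi^*(v)=v$.
\end{proof}

We use form (a) for subcritical pencils. We use form (b) for critical pencils and their perturbations, and then set $t=0$, $v=0$ and
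\begin{equation}\label{beta}
\beta=\Tr u^4=\frac{\Tr(VV')^2}{(\Tr VV')^2}.
\end{equation}
For any direct sum of pencils satisfying \eqref{fix}, the positive map $\Phi^*\Phi$ fixes a positive definite matrix. Its spectral radius is therefore $1$, and
\begin{equation}\label{contr}
\|\Phi(H)\|\le\|H\|,\qquad\|\Phi^*(H)\|\le\|H\|\qquad\text{for all }H .
\end{equation}

\subsection{Chains of pencils}\label{chain}
From now on we study
\begin{equation}\label{R}
R=e'L_r^{-1}B_rL_{r-1}^{-1}\cdots B_1L_0^{-1}e .
\end{equation}
The $L_j$ are pairwise non-isomorphic stable pencils of sizes $k_j$, subcritical or critical, in normal form with data $u_j,t_j,\beta_j$. The matrices $e,e'$ are constant and nonzero. The $B_j$ are constant and satisfy
\begin{equation}\label{ns}
B_j\ne L_jK+K'L_{j-1}\quad\text{for all constant }K,K' .
\end{equation}
A critical $L_j$ may be replaced by a sequence in form (b) converging to it, with $\sqrt{N/\beta_j}\,(1-a_j^{-2})\to\tau_j$. The matrices $e,e',B_j$ may also be convergent sequences. We suppress this dependence on $N$; limiting quantities refer to the limiting data.

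The inverse of the product in Theorem \ref{T2} has this form. Take $L_j,e_j,e_j'$ from Lemma \ref{lin}, put $B_j=e_je_{j-1}'$, and pass to normal forms. By (A) the $L_j$ are non-isomorphic. If \eqref{ns} failed, multiplication by $p_je_j'L_j^{-1}$ on the left and by $L_{j-1}^{-1}e_{j-1}p_{j-1}$ on the right would give $1\in p_j\F+\F p_{j-1}$, contrary to (B).

Fix $m\ge1$. Put $n_j=k_jm$ and $n=\sum n_j$. We let $L_j$ and $B_j$ act on $\C^{k_j}\otimes\C^m$, and put $\mathbf L=\bigoplus_jL_j\otimes I_m$. The symbols $A_i,\Phi,v$ refer to $\mathbf L$ or to the block under discussion. A vector of $\C^n\otimes\C^N$ is written as an $n\times N$ matrix $y$, so that $\mathbf Ly=A_0y+\sum_iA_iyX_i^T$.

Let $\epsilon_j=N^{-1/2}$ for subcritical $j$ and $\epsilon_j=N^{-1/4}$ for critical $j$. Let $\mathcal F$ be an $n_0\times N$ matrix, independent of $X$, with independent centred complex Gaussian columns of covariance $ee^*\otimes I_m$. Define $y=(y_0;\dots;y_r)$ and its Gram matrix $\rho$ by
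\begin{equation}\label{sys}
L_0y_0=\epsilon_0\mathcal F,\qquad L_jy_j=\epsilon_jB_jy_{j-1}\quad(j\ge1),\qquad \rho=yy^*/N .
\end{equation}

\subsection{Double integral}
Write a given $\rho>0$ as
\[
\rho=(I+J)\diag(\rho_0,\dots,\rho_r)(I+J)^*,
\]
with $J$ strictly block lower triangular. Choose $z_0,\dots,z_r$ supported on disjoint sets of $n_0,\dots,n_r$ columns among the first $n$, with $z_jz_j^*=N\rho_j$. For the deterministic point $y=(I+J)z$, the equations \eqref{sys} are linear conditions on the Gaussian pair $(X,\mathcal F)$:
\begin{equation}\label{eqs}
L_jz_j+R_j=0,\qquad R_0=-\epsilon_0\mathcal F,\qquad R_j=\sum_{l<j}L_jJ_{jl}z_l-\epsilon_jB_jy_{j-1}.
\end{equation}
Given the equations with index less than $j$, the matrix $R_j$ has independent columns with a common covariance $C_j$. Its mean $M_j$ is supported on the columns of $z_0,\dots,z_{j-1}$. Put $\Sigma_j=C_j+\Phi(\rho_j)$.

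Given all the equations, let $M(K)$ be the mean of $\mathbf LKz$, for an $n\times n$ matrix $K$. Let $C(K,K')$ be the cross covariance of corresponding columns of $\mathbf LKz$ and $\mathbf LK'z$.

\begin{prop}\label{exact}
For large $N$, the law of $\rho$ has density $P(\rho)I(\rho)$ on $\{\rho>0\}$, where
\begin{align}
P(\rho)&=c_N(\det\rho)^{-n}\prod_j\Big(\frac{\det\rho_j}{\det\Sigma_j}\Big)^N
e^{-\Tr\Sigma_j^{-1}(NA_0\rho_jA_0^*+M_jM_j^*)},\label{P}\\
I(\rho)&=\Big(\frac N\pi\Big)^{n^2}\int_{\C^{n\times n}}e^{-N\|Q\|^2}
\det\begin{pmatrix}A_0&Q\\-\Phi^*(Q^*)&A_0^*\end{pmatrix}^{N-n}\Delta_\rho(Q)\,dQ\ \ge 0,\label{I}
\end{align}
and $c_N\sim e^{nN}(N/2\pi)^{n^2/2}$. Here $\Delta_\rho$ is a polynomial of degree at most $2n^2$ in the entries of $Q,Q^*$. For invertible $Q$,
\begin{equation}\label{Delta}
\begin{gathered}
\Delta_\rho(Q)=(\det Q)^n(\det\rho)^{-n}\det\mathfrak B,\\
\mathfrak B(K,K')=\Tr\big[Q^*C(K,K')+N^{-1}Q^{-1}M(K)M(K')^*\big],
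\end{gathered}
\end{equation}
with $\det\mathfrak B$ computed in an orthonormal basis of $\C^{n\times n}$. The integrand in \eqref{I} is invariant under $Q\mapsto UQ$ for $U\in\bigoplus_jI_{k_j}\otimes U(m)$.
\end{prop}

\begin{proof}
The density of $y$ is the density at zero of the left sides of \eqref{eqs}, multiplied by $\E[|\det\mathbf L|^2\mid\eqref{eqs}]$. If independent nondegenerate Gaussian noise is added to \eqref{sys}, this is a linear change of variables at fixed $X$. The noise can then be removed, locally uniformly on $\{\rho>0\}$, since $\Phi(\rho_j)>0$.

The matrix $L_jz_j$ is independent of $R_j$ and of the earlier equations. It has mean $A_0z_j$ and column covariance $\Phi(\rho_j)$. So successive conditioning gives the Gaussian factors in \eqref{P}. The law of $y$ is invariant under right multiplication by $U(N)$. Passing from $y$ to $\rho$ therefore contributes the Wishart factor $c_N(\det\rho)^{N-n}$, where
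\[
c_N=N^{nN}(2\pi)^{-n(n-1)/2}\prod_{i=0}^{n-1}\Gamma(N-i)^{-1}.
\]
Stirling's formula gives its asymptotics.

Under the conditioning, $\mathbf L(X)=\mathbf M+\Xi$ with $\mathbf M$ deterministic. The $n\times nN$ row blocks $\Xi_1,\dots,\Xi_N$ of $\Xi$, one for each row of the $X_i$, are independent, identically distributed, centred and circular Gaussian. Put $\mathcal T(Q)=N\E\,\Xi_1^*Q\,\Xi_1$. We claim that
\begin{equation}\label{dual}
\E|\det(\mathbf M+\Xi)|^2=\E_Q\det\begin{pmatrix}\mathbf M&Q\otimes I_N\\-\mathcal T(Q^*)&\mathbf M^*\end{pmatrix},
\end{equation}
where $Q$ has independent complex Gaussian entries of variance $1/N$. Write both sides as Berezin integrals over $\psi,\bar\psi,\chi,\bar\chi$, and take the Gaussian averages. Besides the common factor $\exp(\bar\psi\mathbf M\psi+\bar\chi\mathbf M^*\chi)$, one gets the exponentials of
\[
\sum_{x,\alpha,\alpha'}\E\,\bar\psi_{\alpha x}(\Xi_1\psi)_\alpha(\bar\chi\Xi_1^*)_{\alpha'}\chi_{\alpha'x}
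\quad\text{and}\quad
-\sum_{x,\alpha,\alpha'}\E\,\bar\psi_{\alpha x}\chi_{\alpha'x}(\bar\chi\Xi_1^*)_{\alpha'}(\Xi_1\psi)_\alpha .
\]
These agree by anticommutation, which proves \eqref{dual}.

The conditioning involves only the first $n$ columns of the $X_i$. The conditional mean of each $X_i$ lies in its upper left $n\times n$ corner. Hence
\[
\mathbf M=\Lambda\oplus(A_0\otimes I_{N-n}),\qquad\mathcal T(Q)=\mathcal T_\rho(Q)\oplus(\Phi^*(Q)\otimes I_{N-n})
\]
for certain $n^2\times n^2$ matrices $\Lambda$ and $\mathcal T_\rho(Q)$. This gives \eqref{I} with
\begin{equation}\label{Delta2}
\Delta_\rho(Q)=\det\begin{pmatrix}\Lambda&Q\otimes I_n\\-\mathcal T_\rho(Q^*)&\Lambda^*\end{pmatrix}
=(\det Q)^n\det\big(\mathcal T_\rho(Q^*)+\Lambda^*(Q^{-1}\otimes I_n)\Lambda\big).
\end{equation}
On the vectors $Kz$, the last matrix has the form $N\mathfrak B$, and the inner product is $N\Tr K\diag(\rho_j)K'^*$. This proves \eqref{Delta}. The invariance holds because $U$ commutes with every $A_i$.
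\end{proof}

\section{Hard edge limits}\label{S3}

\subsection{Limiting Gram matrices}
On positive definite $m\times m$ matrices define
\begin{align}
f(W)&=(2\pi)^{-m^2}\vol U(m)\,e^{-\Tr W},\label{fs}\\
f_\tau(W)&=\frac{e^{-\Tr(W-\tau)^2/2}}{(2\pi)^{m^2/2}\pi^{m^2}}\int_{\C^{m\times m}}
e^{-\tau\Tr q^*q-\Tr(q^*q)^2/2}\det(W\otimes I+I\otimes q^*q)\,dq.\label{fc}
\end{align}
The first is the complex Wishart probability density with $m$ degrees of freedom.

\begin{prop}\label{main}
The function $f_\tau$ is a probability density. There are constants $\sigma_j>0$, independent of $m$, such that $\rho$ converges in distribution to $\bigoplus_ju_j\otimes\G_j$. Here, with $\G_{-1}=I_m$, the matrices
\begin{equation}\label{W}
W_j=\sigma_j\G_{j-1}^{1/2}\G_j^{-1}\G_{j-1}^{1/2}\qquad(0\le j\le r)
\end{equation}
are independent. The density of $W_j$ is $f$ for subcritical $j$ and $f_{\tau_j}$ for critical $j$.
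\end{prop}

We find the pointwise limit of $P(\rho)I(\rho)$ in rescaled variables, keeping all constants. The limit has total mass one, so no tail estimate in $\rho$ is needed.

\subsection{Quadratic forms and constants}
Let $Y=Y_0+\sum_iY_ix_i$ be a $k_j\times k_l$ pencil. With $A_i$ and $u$ those of $L_l$, put $Y^\flat=\sum_{i\ge1}Y_iuA_i^*$ and
\[
Y^\circ=Y_0-Y^\flat u^{-1}A_0,\qquad \cov(Y)=\sum_{i\ge1}Y_iuY_i^*-Y^\flat u^{-1}Y^{\flat*}.
\]
Suppose $\rho_l=u\otimes\G$ and condition on $L_lz_l=0$. By Gaussian regression, $(Y\otimes g)z_l$ then has mean $(Y^\circ\otimes g)z_l$ and column covariance $\cov(Y)\otimes g\G g^*$. Both $Y^\circ$ and $\cov(Y)$ vanish exactly when $Y=K'L_l$ for a constant $K'$. Define
\[
\nm Y^2=\Tr u_j^{-1}Y^\circ u_lY^{\circ*}+t_j^2\Tr u_j\cov(Y).
\]

On $k_j\times k_l$ matrices let $\sa H=A_0HA_0$, $\su H=u_jHu_l$ and $\sv=t_jt_l\su$. Set
\begin{equation}\label{HS}
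\begin{gathered}
\HH_{jl}=(1-\Phi^*\sa)\su^{-1}(1-\sa\Phi)-t_j^2t_l^2\,\Phi^*\su\Phi,\\
\mathsf S_{jl}=\begin{pmatrix}1-\Phi\sa&\Phi\sv\Phi^*\\ \sv&1-\sa\Phi^*\end{pmatrix}.
\end{gathered}
\end{equation}

\begin{lemma}\label{forms}
For $H=Ku_l$ we have $\nm{L_jK}^2=\langle H,\HH_{jl}H\rangle$. The operator $\HH_{jl}$ is positive definite for $j\ne l$, and has kernel $\C u_j$ for $j=l$. Moreover
\begin{equation}\label{detS}
\det\mathsf S_{jl}=\det(\su\HH_{jl}),
\end{equation}
and this remains true if $\Phi$ is multiplied by a real number. The kernel of $\mathsf S_{jj}$ has dimension one for subcritical $j$ and two for critical $j$.
\end{lemma}

\begin{proof}
Put $h=\Phi(H)$, so that $(L_jK)^\circ u_l=A_0H-hA_0$. Diagonalise $u_j$ and $u_l$, and let $u_\alpha,a_\alpha$ be the diagonal entries of $u,A_0$. Using $\Phi^*(u)=u$ and $A_0^2+t^2u^2=I$, both sides of the first identity equal
\begin{equation}\label{entry}
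\sum_{\alpha,\alpha'}\frac{|H_{\alpha\alpha'}|^2-2a_\alpha a_{\alpha'}\operatorname{Re}H_{\alpha\alpha'}\bar h_{\alpha\alpha'}
+(a_\alpha^2+a_{\alpha'}^2-1)|h_{\alpha\alpha'}|^2}{u_\alpha u_{\alpha'}} .
\end{equation}

Suppose $\nm{L_jK}=0$. If $j$ is subcritical, then $L_jK=K'L_l$, and Schur's lemma applies. If $j$ is critical, then $H=\Phi(H)A_0$. For subcritical $l$ the operator norm of $A_0$ is less than one, so $H=0$ by \eqref{contr}. For critical $l$ we get $h=H$. Then
\[
\Tr u_j\cov(L_jK)=\Tr u_j(Hu_l^{-1}H^*-hu_l^{-1}h^*)=0,
\]
and Schur's lemma applies again.

Now write $\mathsf S_{jl}=1-\mathsf P\mathsf M\mathsf P'$ with the commuting matrices $\mathsf P=\diag(\Phi,1)$, $\mathsf P'=\diag(1,\Phi^*)$ and with $\mathsf M=\left(\begin{smallmatrix}\sa&-\sv\\-\sv&\sa\end{smallmatrix}\right)$. Then $\mathsf S_{jl}$ has the same determinant and nullity as
\[
1-\mathsf P'\mathsf M\mathsf P=\begin{pmatrix}1-\sa\Phi&\sv\\ \Phi^*\sv\Phi&1-\Phi^*\sa\end{pmatrix}.
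\]
If $t_jt_l>0$, a Schur complement in the block $\sv$ gives \eqref{detS} and the nullity. If $t_jt_l=0$, the matrix is block diagonal and both claims are immediate.
\end{proof}

Write $\det'$ for the determinant on the orthogonal complement of $u_j$. Define
\[
\dd_{jl}=\det(\su\HH_{jl})\quad(j\ne l),\qquad
\dd_{jj}=\begin{cases}\det\su\,\det'\HH_{jj},&j\text{ subcritical},\\ |\det'(1-\Phi)|^2,&j\text{ critical}.\end{cases}
\]
These numbers are positive. Formula \eqref{entry} is symmetric under $H\mapsto H^*$, so $\dd_{jl}=\dd_{lj}$.

For subcritical $j$ put
\[
\sigma_0=t_0^2\Tr u_0ee^*,\qquad\sigma_j=\min_K\nm{L_jK-B_j}^2\quad(j\ge1).
\]
For critical $j\ge1$, Lemma \ref{forms} gives a unique $K_j$ with $(L_jK_j-B_j)^\circ=0$. For critical $j$ put
\[
\hat C_0=ee^*,\qquad\hat C_j=\cov(L_jK_j-B_j)\quad(j\ge1),\qquad\sigma_j=\beta_j^{-1/2}\Tr u_j\hat C_j .
\]
All $\sigma_j$ are positive, by \eqref{ns} and $e\ne0$.

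Finally, let $N_j=N$ for subcritical $j$ and $N_j=N/\beta_j$ for critical $j$, and put
\[
\mathbf N=\prod_jN_j^{m^2/2},\qquad\mathbf D=\prod_{j,l}\dd_{jl}^{m^2/2},\qquad
\mathbf E=e^{-N\|v\|^2}\prod_{j\text{ critical}}a_j^{2n_jN}.
\]

\subsection{The factor $P$}
Let $\tru(H)=(\Tr\otimes\,\mathrm{id})((u_j\otimes I)H)$, an $m\times m$ matrix. Its adjoint $g\mapsto u_j\otimes g$ is an isometry. We use variables $\G_j>0$, $H_j=H_j^*$ and $\hat J_{jl}$, given by
\begin{equation}\label{var}
\rho_j=u_j\otimes\G_j+N^{-1/2}H_j,\quad\tru H_j=0,\qquad J_{jl}=J^0_{jl}+N^{-1/2}\hat J_{jl}.
\end{equation}
For subcritical $j$ we take $J^0_{jl}=0$. For critical $j$ we choose $(J^0_{jl})_{l<j}$ so that $M_j=0$ when $(\hat J_{jl})_{l<j}=0$.

To justify this choice, argue by induction on $j$, with the new variables in a compact set. The earlier equations \eqref{eqs} converge to the independent, nondegenerate conditions $L_lz_l=0$. The mean $M_j$ is affine in $(J_{jl})_l$, and its linear part converges to $\bigoplus_l(K\mapsto(L_jK)^\circ)$. For critical $j$ this map is invertible by Lemma \ref{forms}. So $J^0_{jl}$ exists for large $N$, depends only on earlier variables, and satisfies $N^{1/4}J^0_{jl}\to\delta_{l,j-1}K_j\otimes I$.

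Consequently, for subcritical $j\ge1$,
\begin{equation}\label{Rs}
\sqrt NR_j=\sum_{l<j}\big(L_j\hat J_{jl}-\delta_{l,j-1}B_j+o(1)\big)z_l,
\end{equation}
while for critical $j$,
\begin{equation}\label{Rc}
\sqrt NM_j=\sum_{l<j}\big((L_j\hat J_{jl})^\circ+o(1)\big)z_l,\qquad\sqrt NC_j\to\hat C_j\otimes\G_{j-1}.
\end{equation}
All limits below are locally uniform in the variables \eqref{var}. Put $V_j(W)=W$ for subcritical $j$ and $V_j(W)=(W-\tau_j)^2/2$ for critical $j$.

\begin{lemma}\label{bos}
The product of $\mathbf E\mathbf N^{-1}P(\rho)$ with the Jacobian of \eqref{var} converges. The integral of its limit over the $H_j$ and $\hat J_{jl}$ is
\[
\mathbf D^{-1}\prod_j(2\pi)^{-m^2/2}(\det\G_j)^{-m}e^{-\Tr V_j(W_j)}.
\]
\end{lemma}

\begin{proof}
Write $\bar\rho_j=u_j\otimes\G_j$. We have $\det\rho=\prod\det\rho_j$, and $\rho_{jl}=J_{jl}\rho_l+\cdots$ is a triangular change of variables. So, to leading order, $(N/2\pi)^{n^2/2}(\det\rho)^{-n}d\rho$ is the product of
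\begin{equation}\label{jac}
\Big(\frac N{2\pi}\Big)^{n_j^2/2}\frac{d\rho_j}{(\det\bar\rho_j)^{n_j}}\quad\text{for each }j,\qquad
\frac{(\det\bar\rho_l)^{n_j}}{(\det\bar\rho_j)^{n_l}}\frac{d\hat J_{jl}}{\pi^{n_jn_l}}\quad\text{for each }j>l .
\end{equation}
We treat the $j$-th factor of \eqref{P} together with the share $e^{n_jN}$ of $c_N$.

\emph{Subcritical blocks.} Here $C_j=O(1/N)$. At $C_j=0$ and $M_j=0$ the exponent is $N(n_j-F(\rho_j))$, with $F$ as in \eqref{F}. This function is invariant under $\rho_j\mapsto g\rho_jg^*$ for $g\in I\otimes GL_m$. Expanding, and comparing with \eqref{entry},
\[
F(u_j\otimes I+H)=\|A_0\|^2+\tfrac12\langle H,\HH_{jj}H\rangle+O(\|H\|^3).
\]
The constant term gives $e^{N\|v\|^2}$ for this block, which is cancelled by $\mathbf E$. By \eqref{jac}, integration over $H_j$ gives $(N/2\pi)^{m^2/2}\dd_{jj}^{-m^2/2}(\det\G_j)^{-m}$.

The gradient of $\log\det\Sigma+\Tr\Sigma^{-1}A_0\bar\rho_jA_0$ at $\Sigma=\bar\rho_j$ is $t_j^2u_j\otimes\G_j^{-1}$. Hence $C_j$ and $M_j$ add to the exponent the term
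\begin{equation}\label{add}
-\Tr\bar\rho_j^{-1}M_jM_j^*-N\Tr(t_j^2u_j\otimes\G_j^{-1})C_j+o(1).
\end{equation}
For $j=0$ it tends to $-\Tr W_0$. For $j\ge1$, by \eqref{Rs}, it tends to minus the sum over $l$ of the squared norms of $L_j\hat J_{jl}-\delta_{l,j-1}B_j$. The norm is the tensor product of $\nm\cdot^2$ with $g\mapsto\Tr\G_j^{-1}g\G_lg^*$. The minimum of this sum over $\hat J$ is $\sigma_j\Tr\G_j^{-1}\G_{j-1}=\Tr W_j$.

\emph{Off-diagonal integrals.} For critical $j$, by \eqref{Rc}, the term $\Tr\Sigma_j^{-1}M_jM_j^*$ tends to the same sum of squared norms, with $B_j$ omitted. In both phases, Lemma \ref{forms} shows that the quadratic part in $\hat J_{jl}$ has determinant $\dd_{jl}^{m^2}(\det\bar\rho_l)^{n_j}(\det\bar\rho_j)^{-n_l}$. By \eqref{jac}, integration over $\hat J_{jl}$ gives $\dd_{jl}^{-m^2}=(\dd_{jl}\dd_{lj})^{-m^2/2}$.

\emph{Critical blocks.} Let $\lambda$ run over the eigenvalues of $a_j^2\Sigma_j^{-1}\rho_j$. The remaining factor is
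\[
a_j^{-2n_jN}\exp\Big(-N\sum_\lambda(\lambda-1-\log\lambda)\Big),
\]
and the power of $a_j$ is cancelled by $\mathbf E$. By \eqref{Rc},
\[
\sqrt N(\Sigma_j-a_j^2\rho_j)\to Z=(\Phi-1)H_j+\hat C_j\otimes\G_{j-1}-\sqrt{\beta_j}\,\tau_j\bar\rho_j .
\]
So the exponential tends to $\exp(-\Tr(\bar\rho_j^{-1}Z)^2/2)$. As $H_j$ varies, $Z$ runs over the affine space
\[
\tru Z=\sqrt{\beta_j}\,(\sigma_j\G_{j-1}-\tau_j\G_j),
\]
with Jacobian $\dd_{jj}^{m^2/2}$.

The function $(2\pi)^{-n_j^2/2}(\det\bar\rho_j)^{-n_j}\exp(-\Tr(\bar\rho_j^{-1}Z)^2/2)$ is the density of $\bar\rho_j^{1/2}Z_0\bar\rho_j^{1/2}$, where $Z_0$ is a standard GUE matrix. The image of this matrix under $\tru$ has the law of $\sqrt{\beta_j}\,\G_j^{1/2}Z_1\G_j^{1/2}$, where $Z_1$ is a standard $m\times m$ GUE matrix. Hence integration over $H_j$ gives
\[
N^{m^2/2}\,\dd_{jj}^{-m^2/2}(2\pi\beta_j)^{-m^2/2}(\det\G_j)^{-m}e^{-\Tr(W_j-\tau_j)^2/2}.
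\]
Multiplying all the contributions proves the lemma.
\end{proof}

\subsection{The determinant $\Delta_\rho$}
For $m\times m$ matrices $q_j$, indexed by the critical blocks, and an $n\times n$ matrix $\delta$, put
\begin{equation}\label{Q}
Q=v+\bigoplus_{j\text{ critical}}(\beta_jN)^{-1/4}u_j\otimes q_j+N^{-1/2}\delta .
\end{equation}

\begin{lemma}\label{odd}
As polynomials in the real and imaginary parts of $(q,\delta)$,
\[
\mathbf N^2\Delta_\rho(Q)\longrightarrow\mathbf D^2\prod_j(\det W_j)^m\prod_{j\text{ critical}}\det(W_j\otimes I+I\otimes q_j^*q_j).
\]
\end{lemma}

\begin{proof}
The degrees are bounded, so it suffices to prove pointwise convergence when all $q_j$ are invertible. Write $Q=S\hat QS$, where $S$ is $1$ on subcritical blocks and $N^{-1/8}$ on critical blocks. Then $\hat Q$ tends to the block diagonal matrix with blocks $\hat Q_j=t_ju_j\otimes I$ or $\hat Q_j=\beta_j^{-1/4}u_j\otimes q_j$.

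We compute $\det\mathfrak B$ in the coordinates $H_{jl}=K_{jl}\bar\rho_l$. This replaces $(\det\rho)^{-n}$ in \eqref{Delta} by $(1+o(1))(\det\rho)^n$. Split the $K$ into two kinds.
\begin{itemize}
\item The \emph{soft} directions are $K_{jj}=I\otimes g$, that is $H_{jj}=u_j\otimes g\G_j$.
\item The \emph{massive} directions are the off-diagonal blocks and the diagonal blocks with $\tru H_{jj}=0$.
\end{itemize}
Multiply each basis vector on the left by $S$, and multiply the soft ones also by $\sqrt N$. The factors $S$ turn $(\det Q)^n$ into $(\det\hat Q)^n$. Using $g$ as the soft coordinate leaves a factor $N^{-m^2}(\det\G_j)^{-2m}$ for each $j$.

For massive $K$, the conditional mean and covariance of $\mathbf LKz$ converge to those under the conditions $L_lz_l=0$. For soft $K$, the equations give exactly $\mathbf LKz=-gR_j$. We will see that all the rescaled means and covariances are bounded. Since $\hat Q$ is asymptotically block diagonal, the determinant then factorises over the row blocks $j$.

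\emph{Subcritical $j$.} On the massive block $(j,l)$ the form tends to the tensor product of $t_j^{-1}\HH_{jl}$ with $g\mapsto\Tr g\G_l^{-1}g^*$. Include the shares $(\det\hat Q_j)^{n_l}(\det\bar\rho_l)^{n_j}$ of the prefactor. Then a block with $l\ne j$ contributes $\dd_{jl}^{m^2}$, and the block $l=j$ contributes $\dd_{jj}^{m^2}t_j^{m^2}(\det\G_j)^m$.

For the soft directions use \eqref{Rs}. The terms $gL_j\hat J_{jl}z_l$ come from massive directions, so they do not affect the Schur complement. That complement is the squared distance of $gB_jz_{j-1}$ from the massive directions, namely $t_j^{-1}\sigma_j\Tr g\G_{j-1}g^*$. The same formula holds for $j=0$, since in the limit $\mathcal F$ is centred and independent of $X$. The total contribution of row $j$ is therefore
\[
N^{-m^2}(\det W_j)^m\prod_l\dd_{jl}^{m^2}.
\]

\emph{Critical $j$.} Given the equations with index at most $j$, the mean of $R_j$ is
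\[
M_j-C_j\Sigma_j^{-1}(a_jz_j+M_j).
\]
Conditioning next on equation $l>j$ changes it by $-\operatorname{Cov}(R_j,R_l)\Sigma_l^{-1}(A_0z_l+M_l)$, and this covariance is $O(N^{-1/2})$. Thus, given all the equations, \eqref{Rc} yields
\[
-\sqrt N\,\E R_j=\big((\hat C_j\otimes\G_{j-1})\bar\rho_j^{-1}+o(1)\big)z_j+\sum_{l\ne j}O(1)z_l .
\]
The column covariance of $N^{1/4}R_j$ still tends to $\hat C_j\otimes\G_{j-1}$. We may pass to a subsequence along which the $O(1)$ terms converge, since the answer will not depend on them.

Write the limiting rescaled mean of a vector in row $j$ as $\sum_l\lambda_l\bar\rho_l^{-1}z_l$, and put $\Theta=\sigma_j\G_{j-1}$. A massive $H_{jl}$ contributes $H_{jl}-\Phi(H_{jl})A_0$ to $\lambda_l$. A soft $g$ contributes $\hat C_j\otimes g\G_{j-1}$ to $\lambda_j$, and bounded terms to the other $\lambda_l$. Hence
\[
h:=\tru\lambda_j=\sqrt{\beta_j}\,g\Theta .
\]
The map from the coordinates to $(\lambda_l)_l$ is block triangular. The squared modulus of its determinant is $\beta_j^{m^2}(\det\Theta)^{2m}\prod_l\dd_{jl}^{m^2}$.

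After rescaling, the covariance term of $\mathfrak B$ survives only between soft directions. In the variables $\lambda_l$ the limiting form is
\[
\sum_l\Tr\hat Q_j^{-1}\lambda_l\bar\rho_l^{-1}\lambda_l'^*+\beta_j^{-3/4}\Tr q_j^*h\Theta^{-1}h'^* .
\]
The determinant of the first sum cancels the prefactor. Since
\[
\tru\big(\hat Q_j(u_j\otimes h)\bar\rho_j\big)=\beta_j^{3/4}q_jh\G_j,
\]
the second term multiplies it by the determinant of $h\mapsto h+q_j^*q_jh\G_j\Theta^{-1}$. This equals $(\det W_j)^{-m}\det(W_j\otimes I+I\otimes q_j^*q_j)$. The total contribution of row $j$ is
\[
N_j^{-m^2}(\det W_j)^m\det(W_j\otimes I+I\otimes q_j^*q_j)\prod_l\dd_{jl}^{m^2}.
\]
Multiplying over $j$ proves the lemma.
\end{proof}

\subsection{The integral $I$}
Let $h_j(W)=(2\pi)^{-m^2/2}\vol U(m)$ for subcritical $j$. For critical $j$ let $h_j(W)$ be $\pi^{-m^2}$ times the integral in \eqref{fc}, with $\tau=\tau_j$.

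\begin{lemma}\label{fer}
We have $\mathbf E^{-1}\mathbf N\,I(\rho)\to\mathbf D\prod_j(\det W_j)^mh_j(W_j)$.
\end{lemma}

\begin{proof}
Let $\mathcal M(Q)$ be the $2n\times2n$ matrix in \eqref{I}, and let $\varphi(Q)=-\|Q\|^2+\log\det\mathcal M(Q)$. In the first two steps we use the limiting pencils.

\emph{Step 1: the maxima.} Since $A_0^2+v^2=I$,
\begin{equation}\label{def}
-2\big(\operatorname{Re}\varphi+\|v\|^2\big)=\big(\|Q\|^2-\|\Phi^*(Q)\|^2\big)+\big(\|\mathcal M\|^2-2n-\log|\det\mathcal M|^2\big).
\end{equation}
The first bracket is nonnegative by \eqref{contr}. The second is nonnegative, and vanishes only if $\mathcal M$ is unitary.

If $\mathcal M$ is unitary, then $Q$ and $Q'=\Phi^*(Q)$ satisfy
\[
QQ^*=Q^*Q=Q'Q'^*=Q'^*Q'=v^2,\qquad QA_0=A_0Q' .
\]
So $Q=Uv$ and $Q'=U'v$, where $U,U'$ are unitaries of the subcritical part which commute with $v$, and $UA_0=A_0U'$. On that part put $\tilde A_i=v^{1/2}A_iv^{-1/2}$. Then $\sum_{i\ge1}\tilde A_i^*\tilde A_i=I$ and $\sum_{i\ge1}\tilde A_i^*U\tilde A_i=U'$. It follows that $\sum_{i\ge1}\|U\tilde A_i-\tilde A_iU'\|^2=0$. Thus $UA_i=A_iU'$ for all $i\ge0$.

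By Schur's lemma, $\operatorname{Re}\varphi$ is maximal exactly on the orbit $\mathcal O$ of $v$ under $\bigoplus_jI\otimes U(m)$. Also $\det\mathcal M=1$ on $\mathcal O$.

\emph{Step 2: the Hessian.} Put $\delta'=\Phi^*(\delta^*)$. We have $\mathcal M(v+\delta)=\mathcal M(v)(1+\mathcal E)$ with
\[
\mathcal E=\begin{pmatrix}v\delta'&A_0\delta\\-A_0\delta'&v\delta\end{pmatrix}.
\]
The linear term of $\varphi$ at $v$ vanishes, and its quadratic term is $-\mathfrak q(\delta)$, where
\[
\mathfrak q(\delta)=\|\delta\|^2+\tfrac12\Tr(v\delta)^2+\tfrac12\Tr(v\delta')^2-\Tr A_0\delta A_0\delta' .
\]
In the coordinates $(\delta,\delta^*)$, the operator of $\mathfrak q$ relative to the form $\|\delta\|^2$ is $\mathsf S=\bigoplus_{j,l}\mathsf S_{jl}\otimes\mathrm{id}$.

By \eqref{def}, $\operatorname{Re}\mathfrak q\ge0$, with equality only if $\Phi\Phi^*(\delta)=\delta$ and $\mathcal E^*=-\mathcal E$. The last condition reads
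\[
v\delta=-\delta^*v,\qquad v\delta'=-\delta'^*v,\qquad A_0\delta=\delta'^*A_0 .
\]
It gives $\delta^*+v\delta v-A_0\delta'A_0=0$ and $A_0\delta A_0-v\delta'v=\Phi^*(\delta)$. Hence $\mathsf S(\delta,\delta^*)=0$.

By the nullities in Lemma \ref{forms}, such $\delta$ form exactly the span $\mathcal Z$ of the tangent space of $\mathcal O$ at $v$ and the critical directions $u_j\otimes q_j$. So $\operatorname{Re}\mathfrak q$ is positive definite on $\mathcal Z^\perp$.

We need the determinant of $\mathfrak q$ on $\mathcal Z^\perp$. By \eqref{detS}, the off-diagonal blocks give $\prod_{j\ne l}\dd_{jl}^{m^2}$. A critical diagonal block gives $\dd_{jj}^{m^2}$. A subcritical diagonal block consists of $m^2$ copies of the case $m=1$, where the null direction is $iu_j$. Replace $\Phi$ by $(1-\varepsilon)\Phi$ there. Then
\[
\mathfrak q(iu_j)=\varepsilon+O(\varepsilon^2),\qquad\langle u_j,\HH_{jj}u_j\rangle=2t_j^2\varepsilon+O(\varepsilon^2).
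\]
Comparing first order terms in \eqref{detS} shows that each copy gives $2t_j^2\dd_{jj}$.

\emph{Step 3: Laplace's method.} The coefficients of $\Delta_\rho$ are bounded, by \eqref{Delta2}. Also $\varphi$ converges to its limiting version, and $\operatorname{Re}\varphi\to-\infty$ quadratically in $Q$. So the complement of a fixed neighbourhood of $\mathcal O$ contributes $O(\mathbf Ee^{-c_1N})$ for some $c_1>0$.

Near $\mathcal O$, the invariance in Proposition \ref{exact} reduces the integral to the slice $Q=v+\tilde q+\tilde\delta$. Here $\tilde q=\bigoplus u_j\otimes\tilde q_j$ is in the critical directions and $\tilde\delta\in\mathcal Z^\perp$. The reduction produces the volume $\prod t_j^{m^2}\vol U(m)$ of $\mathcal O$, where the product is over subcritical $j$.

At $\tilde\delta=0$, a critical block contributes to $\varphi$ the term
\[
n_j\log a_j^2-(1-a_j^{-2})\Tr\tilde q_j^*\tilde q_j-\tfrac12\Tr u_j^4\,a_j^{-4}\Tr(\tilde q_j^*\tilde q_j)^2+O(\|\tilde q\|^6).
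\]
The gradient at $\tilde\delta=0$ is block diagonal and vanishes in the subcritical blocks. By \eqref{fix}, the term linear in $\tilde\delta$ is $O(\|\tilde q\|^3\|\tilde\delta\|)$. In a small enough neighbourhood we therefore have
\[
\operatorname{Re}\varphi-N^{-1}\log\mathbf E\le-c_2(\|\tilde\delta\|^2+\|\tilde q\|^4)+CN^{-1/2}\|\tilde q\|^2,\qquad c_2>0 .
\]
In the variables \eqref{Q},
\[
N\varphi-\log\mathbf E\to-\mathfrak q(\delta)-\sum_{j\text{ critical}}\Big(\tau_j\Tr q_j^*q_j+\tfrac12\Tr(q_j^*q_j)^2\Big).
\]
These two facts and Lemma \ref{odd} allow dominated convergence.

Apart from $\Delta_\rho$, a critical block contributes $N_j^{m^2/2}\dd_{jj}^{-m^2/2}\pi^{-m^2}dq_j$ with the quartic weight above. A subcritical block contributes
\[
(N/\pi)^{m^2/2}t_j^{m^2}\vol U(m)\,(2t_j^2\dd_{jj})^{-m^2/2}=N^{m^2/2}\dd_{jj}^{-m^2/2}h_j .
\]
The off-diagonal blocks contribute $\prod_{j\ne l}\dd_{jl}^{-m^2/2}$. With Lemma \ref{odd} this proves the claim, up to the sign of the square root in the Gaussian integral. The sign is positive because $I(\rho)\ge0$.
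\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Multiply the limits in Lemmas \ref{bos} and \ref{fer}. The factors $\mathbf E$, $\mathbf N$ and $\mathbf D$ cancel. For fixed $\G_{j-1}$ we have $dW_j=(\det W_j)^m(\det\G_j)^{-m}d\G_j$. So the density of the variables \eqref{var} converges pointwise. After integration over $H_j$ and $\hat J_{jl}$, its limit is the product of the measures $f(W_j)dW_j$ and $f_{\tau_j}(W_j)dW_j$.

To see that $f_\tau$ has mass one, take $r=0$, $L_0=a+x_1$ and $e=1$. Then $\rho>0$ almost surely. Put $\omega=(I+\sqrt N\rho)^{-1}$. Gaussian regression gives $M(K)=aK\omega z$ and $C(K,K')=K\rho\,\omega K'^*$. Hence
\[
\Delta_\rho(Q)=(\det\omega)^m\det(a^2\omega\otimes I+I\otimes Q^*Q).
\]
By Proposition \ref{exact}, the density of $\omega$ on $0<\omega<I$ is $\det(I-\omega)^{N-m}e^{Na^2\Tr\omega}$ times a polynomial of degree at most $m^2$.

In the variable $W=\sqrt N\omega=(\rho+N^{-1/2})^{-1}$, the first factor tends to $e^{\tau\Tr W-\Tr W^2/2}$ and is bounded by $e^{C\Tr W-\Tr W^2/4}$. The density converges locally uniformly to $f_\tau$, so the coefficients of the polynomial converge. Dominated convergence gives $\int f_\tau=1$.

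In the general case we now have sub-probability densities converging pointwise to a probability density. By Scheff\'e's lemma they converge in $L^1$. In particular the $H_j$ and $\hat J_{jl}$ are tight, and the proposition follows from \eqref{var}.
\end{proof}

\subsection{From Gram matrices to singular values}
The following lemma is a form of the sampling principle of \cite{OV}. Eigenvalues $\lambda_i(\cdot)$ are listed in decreasing order.

\begin{lemma}\label{gram}
Let $Y_N\ge0$ be random matrices, and let $\gamma_1,\gamma_2,\dots$ be independent standard complex Gaussian vectors, independent of $Y_N$. Suppose that $(\gamma_a^*Y_N\gamma_b)_{a,b\le m}$ converges in distribution to $\G^{(m)}$ for every $m$. Then the $\lambda_i(Y_N)$ converge jointly to limits $\lambda_i$, whose law is determined by the laws of the $\G^{(m)}$. Moreover $\sum\lambda_i<\infty$, and
\begin{equation}\label{rep}
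\G^{(m)}\overset{d}{=}\sum_i\lambda_i\zeta_i\zeta_i^*+\lambda_\infty I
\end{equation}
for a random $\lambda_\infty\ge0$, where the $\zeta_i$ are standard Gaussian vectors in $\C^m$, independent of each other and of the $\lambda$'s.
\end{lemma}

\begin{proof}
By the Paley--Zygmund inequality, $\gamma_1^*Y_N\gamma_1\ge\Tr Y_N/2$ with conditional probability at least $1/8$. So $\Tr Y_N$ is tight. Along a subsequence, the eigenvalues and the trace converge jointly, to $(\lambda_i)$ and $\sum\lambda_i+\lambda_\infty$ respectively.

The Gram matrix has the law of $\sum_i\lambda_i(Y_N)\zeta_i\zeta_i^*$. Given $Y_N$, the terms with $i>k$ contribute an entrywise variance at most $(\Tr Y_N)^2/k$. This gives \eqref{rep}.

Put $Y=\diag(\lambda_i)$. The sum in \eqref{rep}, divided by $m$, has the same nonzero eigenvalues as an average of $m$ independent copies of $Y^{1/2}\gamma_1\gamma_1^*Y^{1/2}$. This average has mean square Hilbert--Schmidt distance $(\Tr Y)^2/m$ from $Y$. So $\lambda_i(\G^{(m)})/m\to\lambda_i$ jointly in distribution, which identifies every subsequential limit.
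\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We prove the statement for every chain \eqref{R}, with $s_i$ the reciprocals of the largest singular values of $R(X)$. By Section \ref{chain} this includes the theorem.

Apply Lemma \ref{gram} to $Y_N=N^{-\kappa}R(X)^*R(X)$. The vectors $e\gamma_1,\dots,e\gamma_m$ make up $\mathcal F$, and $N^{-\kappa}=N^{-1}\prod\epsilon_j^2$. By \eqref{sys} and Proposition \ref{main}, the transposed Gram matrix converges to $\Tr(e'u_re'^*)\G_r=c\,\hat\G_r$, where
\begin{equation}\label{c}
c=\Tr(e'u_re'^*)\prod_{j=0}^r\sigma_j,\qquad\hat\G_j=\hat\G_{j-1}^{1/2}W_j^{-1}\hat\G_{j-1}^{1/2},\quad\hat\G_{-1}=I .
\end{equation}
So $(cN^\kappa s_i^2)^{-1}$ converges to a limit $\lambda_i$ whose law depends only on the phases and the $\tau_j$. The $W_j$ are invariant under unitary conjugation, and convolution of unitarily bi-invariant measures on $GL_m(\C)$ is commutative. Hence the order of the factors does not matter.

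For products of distinct variables, with at most one factor replaced by $x+\sqrt b$ and $b=(1-\tau/\sqrt N)^{-1}$, the definitions give $c=\beta=1$. The results \eqref{KZ} and \eqref{FL} then identify the points $\lambda_i^{-1}$ with $\lambda_i>0$. They form the stated determinantal processes when $n_{\rm c}\le1$.

Now take $r=0$, so that $\G^{(m)}=W^{-1}$. On the set where $W\le CI$, both $f$ and $f_\tau$ change by a factor at least $e^{-C'm}$ when $W$ is doubled, with $C'$ independent of $m$. Therefore
\[
\mathbb P(W\le CI)\le2^{-m^2}e^{C'm}\to0\qquad(m\to\infty).
\]
Thus $\lambda_\infty=0$ in \eqref{rep}. It follows that $D_j$ is Hilbert--Schmidt, and that $W_j^{-1}$ has the law of the Gram matrix of $D_j\gamma_1,\dots,D_j\gamma_m$. This Gram matrix is positive definite for every $m$, so $D_j$ has infinite rank.

For general $r$, $\E[\|T\|^2\mid D_0,\dots,D_r]=\prod\|D_j\|^2<\infty$. The matrix $\Gamma_j$ maps vectors with a given Gram matrix to Gaussian sequences with that covariance. By induction, the Gram matrix of $T\gamma_1,\dots,T\gamma_m$ has the law of $\hat\G_r$. It is positive definite for every $m$, so $T$ has infinite rank. The last part of the proof of Lemma \ref{gram} shows that $(\lambda_i)$ has the law of the eigenvalues of $T^*T$. In particular every $\lambda_i$ is positive, and we may take reciprocals.
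\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Parts (i) and (ii) are the case $r=0$ of Theorem \ref{T2}. For (iii), let $\mathbf c$ be a free circular system. By the Haagerup inequality \cite{KS}, the norm of $\sum_{|w|=n}\alpha_ww(\mathbf c)$ is at most $C(n+1)(\sum_{|w|=n}|\alpha_w|^2)^{1/2}$. If $\rr(p)<1$, the series for $p(\mathbf c)^{-1}$ therefore converges in norm. By strong convergence \cite{HT}, $s_1(p(X))$ tends almost surely to the reciprocal of the operator norm of $p(\mathbf c)^{-1}$.
\end{proof}

\section{Product with a source in every factor}\label{S4}

The proof applies to matrix coefficients. It therefore covers the model with several sources raised in \cite{FL}, for sources of a fixed block structure. These sources need be neither normal nor commuting.

\begin{corollary}
Let $G_0,\dots,G_r$ be independent $kN\times kN$ Ginibre matrices with entries of variance $1/(kN)$. Let $b_0,\dots,b_r$ be $k\times k$ matrices with
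\[
\rr(b_j):=k^{-1}\Tr(b_j^*b_j)^{-1}\in[1,\infty].
\]
Call $j$ subcritical if $\rr(b_j)>1$, and put $b_{j,N}=b_j$. Call $j$ critical if $\rr(b_j)=1$, and let $b_{j,N}\to b_j$ with
\[
\Big(\frac{kN}{k^{-1}\Tr(b_j^*b_j)^{-2}}\Big)^{1/2}\big(1-\rr(b_{j,N})\big)\to\tau_j .
\]
Then the conclusions of Theorem \ref{T2} hold for $(G_0+b_{0,N}\otimes I_N)\cdots(G_r+b_{r,N}\otimes I_N)$. If $k=1$, then $c=\prod(1-|b_j|^2)$, the product being over the subcritical $j$.
\end{corollary}

\begin{proof}
Take $L_j=b_j+k^{-1/2}(x^{(j)}_{\alpha\alpha'})$, with $k^2$ separate variables for each $j$, and take $e=e'=B_j=I$. These pencils are stable and pairwise non-isomorphic. Comparing the coefficients of the variables gives \eqref{ns}.

Here $\Phi(V)=k^{-1}(\Tr V)I$, so $\rr(L_j)=\rr(b_j)$. In \eqref{beta} we have $V=(b_j^*b_j)^{-1}$ and $V'=I$, so a critical factor has $\beta_j=k^{-2}\Tr(b_j^*b_j)^{-2}$. For $k=1$, a critical factor has $\sigma_j=1$. A subcritical one has
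\[
\sigma_j=\min_K\big(\big||b_j|K-1\big|^2+(1-|b_j|^2)|K|^2\big)=1-|b_j|^2
\]
for $j\ge1$, and $\sigma_0=t_0^2=1-|b_0|^2$.
\end{proof}

With a single subcritical source this recovers the factor $1-b$ of \cite[Theorem 3.1]{FL}.

The constants are just as easy to compute for a polynomial. For $x_1x_2+x_2x_1-z$ one finds $\rr=\sqrt2/|z|$. At $|z|=\sqrt2$, the linearization in Lemma \ref{lin} has $V=I_3$ and $V'=\diag(2,1,1)$, so that $\beta=3/8$ and $c=6^{-1/2}$. Hence, if $\sqrt{8N/3}\,(1-\sqrt2/|z_N|)\to\tau$, the points
\[
6^{-1/2}N^{3/2}s_i(X_1X_2+X_2X_1-z_N)^2
\]
converge to the process with kernel $\mathcal K^{{\rm h},0}(\cdot,\cdot;\tau)$.

\section{Open problems}\label{S5}

Theorem \ref{T1} covers every irreducible polynomial. For reducible polynomials Theorem \ref{T2} is not a complete classification, and our proofs are restricted to complex Gaussian entries.

\begin{itemize}
\item Condition (B) cannot be dropped. For distinct $a,b$ in the open unit disc, partial fractions and Theorem \ref{T1} show that $s_1((X_1-a)(X_1-b))$ is at least of order $N^{-1}$, rather than of order $N^{-3/2}$. It remains to describe the critical limits when (B) fails, or when supercritical factors stand between the others.
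\item Repeated critical factors, as in $(X_1-1)^2$, are excluded by (A). We expect them to give new exponents and new limit laws.
\item For $n_{\rm c}\ge2$, find the correlation functions of the limit in Theorem \ref{T2}.
\item Extend the critical limit to real or non-Gaussian entries, and to polynomials that also involve the adjoints $X_i^*$.
\end{itemize}

\end{document}
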